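# Finite Dimensionality for Harmonic Maps of Polynomial Growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a complete manifold with non-negative Ricci curvature, and let $N$ be a Hadamard manifold with sectional curvature at most $-1$. We prove that the harmonic maps $M\to N$ of polynomial growth of a given order form a space of finite covering dimension. This extends to negatively curved targets the theorem of Colding and Minicozzi on harmonic functions, which had been conjectured by Yau. No lower bound on the curvature of $N$ is assumed.

We also show that each such map stays within logarithmic distance of a bounded number of geodesic rays, which was known only under stronger hypotheses on $N$. For symmetric spaces of higher rank, finite dimensionality is proved for maps satisfying a uniform regularity condition at infinity.

**Contents**

1. Introduction
2. Harmonic Maps of Polynomial Growth
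3. Confinement to a Star
4. Covering Families of Harmonic Maps
5. The Dimension Estimate
6. Symmetric Spaces of Higher Rank

Appendix A. Estimates for the Second Variation

## 1. Introduction

Let $(M^n,g)$ be a complete, connected, non-compact Riemannian manifold with $\mathrm{Ric}\ge 0$. Let $N^m$ be a Hadamard manifold, that is, a complete simply connected manifold of non-positive curvature. Fix $p\in M$ and $o\in N$, and write $|x|$ for the distance from $p$ to $x$. A harmonic map $u:M\to N$ has **polynomial growth of order $d\geq 1$** if
$$\operatorname{dist}(o,u(x))\le C(1+|x|)^d \tag{1.1}$$
for some constant $C$. We denote the set of these maps by $\mathcal H_d(M,N)$ and give it the topology of locally uniform convergence.

When $N=\mathbb R$ this set is a vector space, and Yau conjectured that its dimension is finite [Ya]. The conjecture was proved by Colding and Minicozzi [CM1], who also obtained the bound $C(n)d^{n-1}$ [CM2]. Li gave a short proof that applies to any linear space of sections satisfying a mean value inequality [Li1]. Kleiner later adapted the method to give a new proof of Gromov's theorem on groups of polynomial growth [Kl].

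Less is known for curved targets. Cheng's gradient estimate shows that harmonic maps of sublinear growth are constant [Ch]. Harmonic embeddings $\mathbb C\to\mathbb H^2$ of polynomial growth are described by polynomial Hopf differentials, and their images are ideal polygons [WA, HTTW]. See [Gu, GS] for refinements and for maps to $\mathbb H^3$.

The closest general result is due to Li and Wang [LW]. They showed that if the curvature of $N$ is pinched between two negative constants, or if $N$ is a visibility surface, then the image of each $u\in\mathcal H_d(M,N)$ lies in the convex hull of a bounded number of points, allowing points at infinity. This is a finiteness statement about a single map. It leaves open the direct analogue of Yau's question, namely whether the space $\mathcal H_d(M,N)$ is finite dimensional. To our knowledge this has been known for curved targets only in the planar setting above.

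The linear theory does not answer the question, because a curve in $\mathcal H_d(M,N)$ need not have velocity of polynomial growth. Already for the rotations of a map into $\mathbb H^2$, the velocity grows like the exponential of (1.1). Nor can one directly count distinguishable maps, since the images lie in balls of exponentially large volume. If the curvature of $N$ is unbounded below there is a further obstacle. The convex hull of every neighborhood of a point at infinity can be all of $N$ [An, Bo], so the convex functions used in the pinched case are unavailable.

Our proof separates the exponentially sensitive parameters from the others. The former are the directions of finitely many rays in $N$. Once these are fixed, we count maps one scale at a time, in the spirit of the doubling arguments of [CM1, Kl], with Ramsey's theorem taking the place of linear algebra. At the finest resolution we use the curvature term in the equation for the distance between two maps. This term is very large in the directions transverse to the image, and it forces nearby maps to differ essentially by a displacement along a geodesic. The same mechanism underlies the estimates of Wolf and Minsky for high energy maps between surfaces [Wo, Mi].

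Sections 2–3 study a single map and produce the rays. Sections 4–5 study families of maps and prove the dimension estimate. Section 6 treats symmetric spaces of higher rank.

### 1.1. Main Results

For a finite set $\Sigma$ of geodesic rays issuing from $o$, the **star** $\mathrm{St}(\Sigma)\subset N$ is the union of these rays. The first result is a substitute for the theorem of Li and Wang that needs no lower curvature bound.

**Theorem 1.1.** *Suppose that $N$ has sectional curvature at most $-1$. For each $u\in\mathcal H_d(M,N)$ there are a set $\Sigma$ of at most $C(n)d^{n-1}$ rays and a constant $A$ such that*
$$\operatorname{dist}\big(u(x),\mathrm{St}(\Sigma)\big)\le A\log(2+|x|)\qquad\text{for all }x\in M. \tag{1.2}$$

This is proved in Section 3. It is used in Section 5 to obtain the main result. Throughout, $\dim$ denotes covering dimension.

**Theorem 1.2.** *Suppose that $N^m$ has sectional curvature at most $-1$. Then*
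$$\dim\mathcal H_d(M,N)\le C(n)\,d^{n-1}(m-1)+C(n,d).$$

The dimension of a product is at most the sum of the dimensions of its factors. Together with [CM1], this gives the following.

**Corollary 1.3.** *The space $\mathcal H_d(M,N)$ is finite dimensional whenever $N$ is a finite product of Euclidean spaces and Hadamard manifolds with curvature bounded above by negative constants.*

Now let $N$ be a symmetric space of non-compact type and arbitrary rank, with maximal flat $\mathfrak a\subset T_oN$. Each tangent vector $Y$ is conjugate to a unique vector $Y^+$ in the closed positive Weyl chamber. Set
$$\operatorname{gap}(Y)=\min_{\alpha>0}\alpha(Y^+),\qquad \operatorname{gap}(du_x)=\max_{|e|=1}\operatorname{gap}(du_x(e)),$$
where $\alpha$ runs over the positive roots. Fix a function $\phi:(0,\infty)\to[0,1]$ with $\phi(t)\to0$ as $t\to0$, and let $B_r$ be the ball of radius $r$ about $p$. A harmonic map $u$ is **$\phi$-regular of order $d$** if there is a $\lambda>0$ such that, for all $t>0$,
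$$\limsup_{r\to\infty}\ r^{-d}\sup_{B_r}\operatorname{dist}(o,u)\le\lambda,\qquad 
\limsup_{r\to\infty}\frac{|\{x\in B_r:\operatorname{gap}(du_x)<t\lambda r^{d-1}\}|}{|B_r|}\le\phi(t).$$
For example, a harmonic polynomial map $\mathbb R^n\to\mathfrak a$ of degree $d$ is $\phi$-regular for some $\phi$ if its leading term does not take values in a wall. The condition is a quantitative relative of the generic regular semisimplicity assumed for Higgs fields in [Mo].

**Theorem 1.4.** *Let $N$ be a symmetric space of non-compact type. For each $d$ and $\phi$, the space of $\phi$-regular harmonic maps $M\to N$ of order $d$ is finite dimensional.*

**Remark 1.5.** For $M=\mathbb R^n$, maps into a single geodesic show that $\dim\mathcal H_d\ge c(n)d^{n-1}$. Our constant $C(n,d)$ comes from Ramsey's theorem and is far larger. We do not obtain the optimal dependence on $d$.

**Remark 1.6.** The bound in Theorem 1.4 depends on $\phi$. We do not prove that all of $\mathcal H_d(M,N)$ is finite dimensional when $N$ is irreducible of higher rank, or when $N$ is an arbitrary Hadamard manifold.

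## 2. Harmonic Maps of Polynomial Growth

This section collects the analytic facts used later and exhausts $\mathcal H_d(M,N)$ by compact sets. Here $N$ is any Hadamard manifold. The **density** of a subset $E$ of a ball $B$ is $|E|/|B|$, and $\operatorname{avg}_B$ denotes the average over $B$. For maps $u,v:M\to N$ we write
$$h_u(r)=\sup_{B_r}\operatorname{dist}(o,u),\qquad \delta_r(u,v)=\sup_{B_r}\operatorname{dist}(u,v).$$

**Lemma 2.1.** *The following hold with $C=C(n)$.*

1. *The ratio $|B(x,s)|/s^n$ is non-increasing in $s$.*
2. *If $f\ge0$ is continuous and subharmonic on $B(x,2s)$, then $\sup_{B(x,s)}f\le C\operatorname{avg}_{B(x,2s)}f$.*
3. *For each $\eta\in(0,1)$ there is a $\sigma=\sigma(n,\eta)\in(0,1)$ with the following property. Let $f\le\mu$ be continuous and subharmonic on $B(x,4s)$, and let $a>0$. If $f\le\mu-a$ on a subset of $B(x,s)$ of density at least $\eta$, then $f\le\mu-\sigma a$ on $B(x,s)$.*
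4. *If $u$ is harmonic, then $|du|^2$ is subharmonic and $\sup_{B_r}|du|\le Ch_u(2r)/r$.*
5. *Two harmonic maps that agree on a non-empty open set are equal.*

Item (1) is the Bishop–Gromov inequality, and (2) is the mean value inequality [LS]. Item (3) is the weak Harnack inequality applied to $\mu-f$; see [SC, Li2]. Item (4) is the Bochner formula together with Cheng's estimate [Ch], and (5) is due to Sampson [Sa].

Next we compare two maps. For $y,y'\in N$, let $W=\exp_y^{-1}y'$, and let $\Pi:T_{y'}N\to T_yN$ be parallel transport along the geodesic joining them. Let $Q$ be the Hessian at $(y,y')$ of the smooth function $\frac12\operatorname{dist}^2$ on $N\times N$, viewed as a quadratic form. Write $R_Y=-R(\cdot,Y)Y\ge0$ for the Jacobi operator of a vector $Y$. For maps $u,v$ and an orthonormal frame $e_i$ of $M$, put
$$\mathcal Q_{uv}=\sum_i Q\big(du(e_i),dv(e_i)\big).$$

**Lemma 2.2.** *Let $X\in T_yN$ and $X'\in T_{y'}N$.*

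1. *$Q(X,X')\ge|X-\Pi X'|^2$.*
2. *If $N$ has curvature at most $-1$ and $W\neq0$, then $Q(X,X')\ge\frac{|W|^2}{2+|W|}|X^\perp|^2$, where $X^\perp$ is the component of $X$ orthogonal to $W$.*
3. *If $N$ is a symmetric space, then $Q(X,X')\ge\langle R_WX,X\rangle/(2+C_N|W|)$.*
4. *If $u,v$ are harmonic, then $\operatorname{dist}(u,v)$ is subharmonic and*
$$\operatorname{avg}_{B_{2r}}\mathcal Q_{uv}\le C(n)\,\delta_{4r}(u,v)^2/r^2. \tag{2.1}$$

These are forms of the second variation formula, as used in [SY]. The proof is given in Appendix A.

**Definition 2.3.** For an integer $\Lambda\ge1$, let $K(\Lambda)$ be the set of harmonic maps satisfying
$$h_u(r)\le\Lambda r^d\ \text{ for } r\ge1,\qquad h_u(r)\ge r/\Lambda\ \text{ for } r\ge\Lambda.$$
Set $\kappa=8^{4d}$. A radius $r$ is **doubling** for $u$ if $h_u(8r)\le\kappa h_u(r)$.

**Lemma 2.4.** *Each $K(\Lambda)$ is compact, and $\delta_1$ is a metric inducing its topology. Every non-constant map in $\mathcal H_d(M,N)$ lies in some $K(\Lambda)$. If $u\in K(\Lambda)$ and $8^J\ge\Lambda^2$, then at least $J/2$ of the radii $8^j$ with $J\le j<2J$ are doubling for $u$.*

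*Proof.* Compactness follows from Lemma 2.1(4), the Arzelà–Ascoli theorem and elliptic regularity. By Lemma 2.1(5), $\delta_1$ is a continuous metric on this compact space, so it induces the topology. If $du(x)\ne0$, then Lemma 2.1(4) gives $h_u(2r)\ge r|du(x)|/C$ for $r>|x|$, which proves the second assertion. Finally, $h_u$ is non-decreasing and
$$h_u(8^{2J})/h_u(8^J)\le\Lambda^2\,8^{2Jd-J}\le\kappa^{J/2}.$$
Hence at most $J/2$ of the $J$ radii fail to be doubling. ∎

## 3. Confinement to a Star

In this section $N$ has curvature at most $-1$. We prove Theorem 1.1 in a uniform form. Fix $u\in K(\Lambda)$ and let $\ell=\operatorname{dist}(o,u)$, which is subharmonic. Constants written $C_\Lambda$ depend only on $n$, $d$ and $\Lambda$.

We will use the following fact twice. If $U$ is a component of $\{\ell>t\}\cap B_R$, then $(\ell-t)1_U$ is continuous and subharmonic on $B_R$.

Two lemmas are needed. The first says that the direction of $u$, seen from $o$, is almost constant on connected sets where $\ell$ is large. Let $\pi_s$ be the nearest point projection onto the closed ball of radius $s$ about $o$. By the Rauch comparison theorem, its local Lipschitz constant at a point at distance $t\ge s$ from $o$ is at most $\sinh s/\sinh t$. Thus, at every point $y$, this constant is at most
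$$e^{s-\operatorname{dist}(o,y)}. \tag{3.1}$$

**Lemma 3.1.** *If $R\ge1$ and $U\subset\{\ell\ge t\}\cap B_R$ is connected, then for every $s\geq 0$,*
$$\operatorname{diam}\pi_s(u(U))\le C_\Lambda R^{nd}e^{s-t}.$$

*Proof.* By Lemma 2.1(4), we have $|du|\le1/\varepsilon$ on $B_{2R}$, where $\varepsilon=R^{1-d}/C_\Lambda\le1$. By Lemma 2.1(1), $B_R$ is covered by at most $C_\Lambda R^{nd}$ open balls of radius $\varepsilon$ centered in $B_R$. On any of these balls that meets $U$ we have $\ell\ge t-2$. By (3.1), its image under $\pi_s\circ u$ has diameter at most $2e^{s-t+2}$. Since $U$ is connected, any two of its points are joined by a chain of distinct such balls. ∎

The second lemma says that $\ell$ keeps growing in each component of a superlevel set.

**Lemma 3.2.** *There are $\beta=\beta(n,d)>1$ and $R_0=R_0(n,d,\Lambda)$ with the following property. Let $R\ge R_0$ and $x\in B_R$, and let $U$ be the component of $\{\ell>\ell(x)-1\}\cap B_{R^\beta}$ containing $x$. Then $U$ contains a point $x'$ with $\ell(x')\ge\ell(x)+R$.*

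*Proof.* Take $\beta\ge4d+4$, to be enlarged below, and suppose that there is no such point. Then $f=(\ell-\ell(x)+1)1_U$ is subharmonic on $B_{R^\beta}$, with $f(x)=1$ and $f\le R+1$. Moreover $\ell\le\Lambda R^d+R$ on $U$.

Let $J$ be the largest integer with $8^{2J}\le R^\beta$, so that $8^J\ge R^{2d+2}/8$. Let $r=8^j$ be a doubling radius with $J\le j<2J$. By Lemma 2.1(2),
$$h_u(r)\le C(\Lambda R^d+R)+C\kappa\,h_u(r)\,\frac{|B_{2r}\setminus U|}{|B_{2r}|}.$$
Since $h_u(r)\ge r/\Lambda$, the first term is at most $h_u(r)/2$ if $R_0$ is large. Therefore $f$ vanishes on a subset of $B_{2r}$ of density at least $1/(2C\kappa)$. Lemma 2.1(3) now gives
$$\sup_{B_r}f\le(1-\sigma)\sup_{B_{8r}}f,\qquad \sigma=\sigma(n,d).$$
By Lemma 2.4 there are at least $J/2$ such radii, so $1\le(1-\sigma)^{J/2}(R+1)$. But $J\ge\beta\log R/(2\log8)-1$. This is a contradiction once $\beta$ is large in terms of $n$ and $d$. ∎

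Given $A$, call a finite set $\Sigma$ of rays from $o$ **admissible** for $u$ if (1.2) holds.

**Proposition 3.3.** *There are $k_0\le C(n)d^{n-1}$ and $A=A(n,d,\Lambda)$ such that every $u\in K(\Lambda)$ has an admissible set $\Sigma(u)$ with $1\le\#\Sigma(u)\le k_0$ that is contained in every other admissible set.*

*Proof.* *Step 1: construction of rays.* Let $x_0\in M$, and set $R=\max(R_0,|x_0|+1)$ and $R_i=R^{\beta^i}$. Repeated use of Lemma 3.2 gives points $x_i\in B_{R_i}$ with $\ell(x_{i+1})\ge\ell(x_i)+R_i$. The points $x_i$ and $x_{i+1}$ lie in a connected subset of $\{\ell>\ell(x_i)-1\}\cap B_{R_{i+1}}$. By Lemma 3.1,
$$\operatorname{dist}\big(\pi_su(x_i),\pi_su(x_{i+1})\big)\le C_\Lambda R_i^{\beta nd}e^{s-\ell(x_i)}.$$
After enlarging $R_0$, the right side decreases by at least a factor of $2$ each time $i$ increases by one. Hence $\pi_su(x_i)$ converges, for each $s$, to a point $\xi(s)$ at distance $s$ from $o$. Since $\pi_s\pi_{s'}=\pi_s$ for $s\le s'$, the curve $\xi$ is a geodesic ray. Summing the estimates gives
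$$\operatorname{dist}\big(\pi_su(x_i),\xi(s)\big)\le 2C_\Lambda R_i^{\beta nd}e^{s-\ell(x_i)}.$$
Choose $s=\ell(x_i)-\log(2C_\Lambda R_i^{\beta nd})$ if this is positive, and $s=0$ otherwise. In either case we obtain, with a larger constant,
$$\operatorname{dist}(u(x_i),\xi)\le C_\Lambda\log R_i. \tag{3.2}$$

Let $\Sigma(u)$ be the set of all rays that arise in this way. The case $i=0$ of (3.2) gives (1.2) for $\Sigma(u)$, with $A=A(n,d,\Lambda)$. Put $\gamma=\beta^{-2}$. For $i\geq 1$ we have $\ell(x_i)\ge R_{i-1}=R_{i+1}^{\gamma}$. It follows that for each $\xi\in\Sigma(u)$ and every sufficiently large radius, which we again call $R$, there is a point $x\in B_R$ with
$$\ell(x)\ge R^\gamma,\qquad \operatorname{dist}(u(x),\xi)\le C_\Lambda\log R. \tag{3.3}$$
Distinct rays from $o$ diverge at least linearly. So (3.3) implies that $\xi$ belongs to every admissible set.

*Step 2: counting the rays.* This is a finite range version of the counting arguments in [Li1, LW]. Let $\xi_1,\dots,\xi_k\in\Sigma(u)$ be distinct, and let $R$ be large. For each $a$, choose a point for $\xi_a$ as in (3.3), and let $U_a$ be the component of $\{\ell>R^\gamma-1\}\cap B_{R^2}$ containing it. By (3.1), (3.3) and Lemma 3.1, the set $\pi_1(u(U_a))$ converges to the point $\xi_a(1)$ as $R\to\infty$. The sets $U_a$ are therefore disjoint for large $R$.

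Let $f_a=(\ell-R^\gamma+1)1_{U_a}$ and $\mu_a(r)=\sup_{B_r}f_a$. Then $\mu_a(R)\ge1$ and $\mu_a(R^2)\le\Lambda R^{2d}$. Consider the radii $r_j=(1+\frac1{2d})^jR$ for $0\le j\le I$, where $I$ is maximal subject to $r_I<R^2$. For large $R$ we have $I\ge d\log R$, so
$$\sum_{j<I}\log\frac{\mu_a(r_{j+1})}{\mu_a(r_j)}\le\log\Lambda+2d\log R\le 3I$$
for each $a$. All terms are non-negative. Hence there is a $j$ such that $\mu_a(r_{j+1})\le e^6\mu_a(r_j)$ for at least $k/2$ of the indices $a$.

For such an index, the maximum principle gives a point $z_a$ with $|z_a|=r_j$ and $f_a(z_a)=\mu_a(r_j)$. Set $s=r_j/(2d)$. The ball $B(z_a,s)$ lies in the shell $E=B_{r_j+s}\setminus B_{r_j-s}$, whose outer radius is $r_{j+1}$. Items (2) and (1) of Lemma 2.1 give
$$|U_a\cap E|\ge C^{-1}|B(z_a,s)|\ge C^{-1}(6d)^{-n}|B_{r_{j+1}}|,\qquad |E|\le\tfrac nd|B_{r_{j+1}}|.$$
Since the $U_a$ are disjoint, $k\le C(n)d^{n-1}$. ∎

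*Proof of Theorem 1.1.* The assertion is trivial for constant maps. For the others it follows from Lemma 2.4 and Proposition 3.3. ∎

## 4. Covering Families of Harmonic Maps

This section gives two ways to cover a family of harmonic maps by boundedly many subfamilies that have smaller diameter on a smaller ball. In both, each pair of well separated maps is colored by a ball on which their distance is under control. Ramsey's theorem then supplies several maps for which this ball is the same.

### 4.1. A General Covering Lemma

The first lemma holds for every Hadamard manifold $N$. It reduces the covering problem to a pointwise packing problem in $N$.

**Lemma 4.1.** *For each $\theta\in(0,1)$ and each integer $L\ge2$, there are $P=P(n,\theta,L)$ and $\eta=\eta(n,\theta,L)>0$ with the following property. Let $\mathcal F$ be a set of harmonic maps of $\delta_{8r}$-diameter at most $\rho$. Suppose that for all $u_1,\dots,u_L\in\mathcal F$, the set*
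$$\{x\in B_{2r}:\ \operatorname{dist}(u_a(x),u_b(x))\ge\theta\rho/4\ \text{ for all }a\ne b\} \tag{4.1}$$
*has density at most $\eta$ in $B_{2r}$. Then $\mathcal F$ is a union of $P$ sets of $\delta_r$-diameter at most $\theta\rho$.*

*Proof.* Let $\sigma=\sigma(n,L^{-2})$ be as in Lemma 2.1(3), and choose $I$ with $(1-\sigma/2)^I<\theta/2$. Set $s_i=4^{-i}r$, and let $Z$ be a maximal $s_I$-separated subset of $B_r$. Then $\#Z\le C4^{nI}$.

Let $u,v\in\mathcal F$ satisfy $\delta_r(u,v)>\theta\rho/2$, and put $f=\operatorname{dist}(u,v)$. For some $z\in Z$, the numbers
$$\mu_i=\sup_{B(z,s_i)}f,\qquad 0\le i\le I,$$
all lie in $(\theta\rho/2,\rho]$. Hence $\mu_i>(1-\sigma/2)\mu_{i-1}$ for some $i\geq 1$. By Lemma 2.1(3), we have $f>\mu_{i-1}/2>\theta\rho/4$ on $B(z,s_i)$ outside a set of density less than $L^{-2}$. Color the pair $\{u,v\}$ by $(z,i)$.

The number of colors is bounded in terms of $n$, $\theta$ and $L$. By Ramsey's theorem there is a $P$ such that any $P$ maps with pairwise $\delta_r$-distances greater than $\theta\rho/2$ include $L$ maps whose pairs all have one color $(z,i)$. For these $L$ maps, the set (4.1) contains at least half of $B(z,s_i)$. Its density in $B_{2r}$ is thus at least $\frac12(3\cdot4^I)^{-n}$. Choosing $\eta$ smaller than this number excludes such maps.

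A maximal family with pairwise distances greater than $\theta\rho/2$ therefore has fewer than $P$ members. The closed balls of radius $\theta\rho/2$ about its members cover $\mathcal F$. ∎

### 4.2. The Transverse Estimate

The second lemma gains only a factor of $2$ over many scales. Its advantage is that it works at arbitrarily fine resolution, with no lower bound on the curvature of $N$.

**Lemma 4.2.** *Suppose that $N$ has curvature at most $-1$. There are integers $I,P'$ and a number $\varepsilon_0>0$, depending only on $n$ and $d$, with the following property. Let $r_1<\dots<r_I$ be powers of $8$, and let $\mathcal F$ be a set of harmonic maps of $\delta_{8r_I}$-diameter at most $\rho$. Suppose that for all $u\in\mathcal F$ and all $i$,*
$$h_u(8r_i)\le2\kappa h_u(r_i),\qquad 1+\rho+\operatorname{dist}(o,u(p))\le\varepsilon_0h_u(r_i). \tag{4.2}$$
*Then $\mathcal F$ is a union of $P'$ sets of $\delta_{r_1}$-diameter at most $\rho/2$.*

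*Proof.* All constants in this proof depend only on $n$ and $d$. We take $\varepsilon_0\le\frac12$.

*Step 1: the differential is large on a set of definite density.* Let $u\in\mathcal F$, $r=r_i$ and $h=h_u(r)$. By (4.2) and Lemma 2.1(4),
$$\sup_{B_r}|du|\ge h/(2r),\qquad \sup_{B_{2r}}|du|\le Ch/r.$$
Apply Lemma 2.1(2) to $|du|^2$. This gives constants $c_0,\omega>0$ such that
$$|du|\ge c_0h/r\quad\text{on a subset of }B_{2r}\text{ of density at least }\omega. \tag{4.3}$$

*Step 2: coloring.* Let $\sigma=\sigma(n,\omega/6)$, and choose $I$ with $(1-\sigma/10)^I<\frac14$. Suppose that $u,v\in\mathcal F$ satisfy $\delta_{r_1}(u,v)>\rho/4$. Then for some $i$,
$$\delta_{2r_i}(u,v)>(1-\sigma/10)\mu,\qquad\text{where }\mu=\delta_{8r_i}(u,v)\in(\rho/4,\rho].$$
By Lemma 2.1(3), we have $0.9\mu<\operatorname{dist}(u,v)\le\mu$ on $B_{2r_i}$ outside a set of density less than $\omega/6$. Color the pair by $i$ together with the integer $l\in[0,14]$ for which $1.1^{-l-1}<\mu/\rho\le1.1^{-l}$.

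As in Lemma 4.1, it suffices to show that no three maps $u_1,u_2,u_3$ have all their pairs of one color. Suppose that they do, and let $r=r_i$ be the corresponding radius. By (2.1), the three functions $\mathcal Q_{u_au_b}$ are at most $C\rho^2/r^2$ on $B_{2r}$ outside a set of density $\omega/4$. The exceptional sets have total density at most $3\omega/4$. So there is a point $x$ outside all of them at which (4.3) holds for $u_1$.

At this point the three distances $f_{ab}=\operatorname{dist}(u_a(x),u_b(x))$ satisfy
$$f_{ab}\ge\rho/5,\qquad \frac{\max f_{ab}}{\min f_{ab}}\le\frac{1.1}{0.9}<\sqrt2. \tag{4.4}$$

*Step 3: the three points are almost collinear.* Choose a unit vector $e\in T_xM$ such that the vectors $X_a=du_a(e)$ satisfy $|X_1|\ge c_0h_{u_1}(r)/(\sqrt n\,r)$. Let $\nu_{ab}$ be the unit vector at $u_a(x)$ pointing towards $u_b(x)$. Items (1) and (2) of Lemma 2.2, with (4.4) and (4.2), give
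$$|X_a-\Pi X_b|+|X_a-\langle X_a,\nu_{ab}\rangle\nu_{ab}|\le C(1+\rho)/r\le C\varepsilon_0|X_1|.$$
Fix $\varepsilon_0$ so that the right side is at most $|X_1|/10$.

Then $|X_a|\ge0.9|X_1|$ for each $a$. There is a sign $s_{ab}=\pm1$ such that $X_a$ makes an angle less than $\pi/8$ with $s_{ab}\nu_{ab}$. Since $\Pi\nu_{ba}=-\nu_{ab}$, we also have $s_{ab}=-s_{ba}$.

If the two signs at each vertex were equal, then
$$s_{12}=-s_{21}=-s_{23}=s_{32}=s_{31}=-s_{13}=-s_{12},$$
which is absurd. So $s_{ab}=-s_{ac}$ at some vertex $a$, and the angle between $\nu_{ab}$ and $\nu_{ac}$ exceeds $\pi/2$. The law of cosines in non-positive curvature gives $f_{bc}^2\ge f_{ab}^2+f_{ac}^2$. This contradicts (4.4). ∎

## 5. The Dimension Estimate

We now prove Theorem 1.2, so $N$ again has curvature at most $-1$. We use three classical facts about separable metric spaces [HW, Chapters III, VI and VII].

- A countable union of closed sets of dimension at most $D$ has dimension at most $D$.
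- If $F:K\to Y$ is continuous and $K$ is compact, then $\dim K\le\dim Y+\sup_y\dim F^{-1}(y)$.
- Covering dimension is at most Hausdorff dimension.

We first treat maps that share a star. Let $k_0$ and $A$ be as in Proposition 3.3.

**Proposition 5.1.** *Let $\Sigma$ be a set of at most $k_0$ rays from $o$. Let $K_\Sigma$ be the set of maps in $K(\Lambda)$ for which $\Sigma$ is admissible. Then $(K_\Sigma,\delta_1)$ has Hausdorff dimension at most $C(n,d)$.*

*Proof.* Let $J$ be a large integer. We descend from the radius $8^{4J}$ to the radius $8^J$ in two stages.

*Step 1: from polynomial to logarithmic resolution.* Set
$$\theta=8^{-3d},\qquad T=A\log(2+8^{4J}),\qquad \rho_*=16T/\theta,$$
and fix an integer $L>k_0(16/\theta+1)$ depending only on $n$ and $d$.

We claim that if $\rho\ge\rho_*$, then the $T$-neighborhood of $\mathrm{St}(\Sigma)$ does not contain $L$ points with pairwise distances in $[\theta\rho/4,\rho]$. Indeed, nearest points on the star would have pairwise distances in $[\theta\rho/8,2\rho]$, and each ray contains at most $16/\theta+1$ such points.

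It follows that the set (4.1) is empty whenever $\mathcal F\subset K_\Sigma$ has $\delta_{8r}$-diameter at most $\rho$, with $\rho\ge\rho_*$ and $8r\le8^{4J}$. Put
$$\rho_i=\max\big(2\Lambda8^{4Jd}\theta^i,\ \rho_*\big).$$
The set $K_\Sigma$ has $\delta_{8^{4J}}$-diameter at most $\rho_0$. By Lemma 4.1 and induction on $i$, it is a union of $P^i$ sets of $\delta_{8^{4J-i}}$-diameter at most $\rho_i$. For large $J$ we have $\rho_{2J}=\rho_*$. Thus $K_\Sigma$ is a union of $P^{2J}$ sets of $\delta_{8^{2J}}$-diameter at most $\rho_*\le C_\Lambda J$.

*Step 2: below logarithmic resolution.* Let $\mathcal F$ be one of these sets, and fix $u_0\in\mathcal F$. By Lemma 2.4, at least $J/2$ of the radii $8^j$ with $J\le j<2J$ are doubling for $u_0$. For $u\in\mathcal F$ and $8^J\le r\le8^{2J}$ we have
$$|h_u(r)-h_{u_0}(r)|\le C_\Lambda J,\qquad h_u(r)\ge8^J/\Lambda,\qquad \operatorname{dist}(o,u(p))\le\Lambda.$$
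For large $J$, therefore, (4.2) holds at each of these doubling radii, for every $u\in\mathcal F$ and every $\rho\le\rho_*$.

Arrange the doubling radii into $\lfloor J/(2I)\rfloor$ consecutive groups of $I$ radii, discarding any that are left over. Apply Lemma 4.2 to the groups in decreasing order. This covers $\mathcal F$ by at most $(P')^J$ sets of $\delta_1$-diameter at most $\rho_*2^{-\lfloor J/(2I)\rfloor}$.

Altogether, $K_\Sigma$ is covered by $(P^2P')^J$ sets of $\delta_1$-diameter at most $C_\Lambda J\,2^{-J/(2I)}$. Letting $J\to\infty$ shows that its Hausdorff dimension is at most $2I\log_2(P^2P')$. This number depends only on $n$ and $d$. ∎

*Proof of Theorem 1.2.* Identify the rays from $o$ with the unit sphere $S^{m-1}\subset T_oN$. Fix $\Lambda$, and let $K_k$ be the set of maps in $K(\Lambda)$ that have an admissible set of at most $k$ rays. Condition (1.2) is closed under simultaneous convergence of the map and the rays. Since $S^{m-1}$ is compact, each $K_k$ is closed. By Proposition 3.3,
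$$K_0=\emptyset,\qquad K_{k_0}=K(\Lambda),\qquad K_k\setminus K_{k-1}=\{u\in K(\Lambda):\#\Sigma(u)=k\}.$$

The assignment $u\mapsto\Sigma(u)$ sends $K_k\setminus K_{k-1}$ to the manifold of $k$-element subsets of $S^{m-1}$, which has dimension $k(m-1)$. We claim that it is continuous. Let $u_i\to u$ in $K_k\setminus K_{k-1}$. Every subsequential limit of $\Sigma(u_i)$ has at most $k$ elements and is admissible for $u$. It therefore contains $\Sigma(u)$, and so equals $\Sigma(u)$. This proves the claim.

The fibers of this map have dimension at most $C(n,d)$, by Proposition 5.1. Hence every compact subset of $K_k\setminus K_{k-1}$ has dimension at most $k_0(m-1)+C(n,d)$.

Each $K_k\setminus K_{k-1}$ is a countable union of compact sets. By Lemma 2.4, these sets, for all $k$ and $\Lambda$, cover the non-constant maps in $\mathcal H_d(M,N)$. The constant maps form a closed copy of $N$, of dimension $m$. The countable sum theorem completes the proof. ∎

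## 6. Symmetric Spaces of Higher Rank

This section proves Theorem 1.4. There is no star in this setting. Instead we fix the values of the maps at finitely many distant points, and show that nearby maps then differ essentially by a displacement along a flat.

Let $G$ be the identity component of the isometry group of $N$. We recall some structure theory [He]. The function $\operatorname{gap}$ is $G$-invariant, and it is Lipschitz on each tangent space. Suppose that $Y\in T_yN$ has $\operatorname{gap}(Y)>0$. All elements of $G$ that carry $Y^+$ to $Y$ restrict to the same isometric embedding $\iota_Y:\mathfrak a\to T_yN$. Its image is $\ker R_Y$, and $R_Y\ge\operatorname{gap}(Y)^2$ on the orthogonal complement of this image.

In polar coordinates on $T_yN$, the direction belonging to a root $\alpha$ is stretched by the factor $\alpha(Y^+)$. Consequently
$$\|\iota_Y-\iota_{Y'}\|\le C_N\frac{|Y-Y'|}{\operatorname{gap}(Y)}\qquad\text{if }\ |Y-Y'|\le\operatorname{gap}(Y)/C_N. \tag{6.1}$$
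Parallel transport along a geodesic is induced by an element of $G$, so $\Pi\iota_Y=\iota_{\Pi Y}$.

We now fix constants. Set $\theta=8^{-d-1}$. Choose $L$ so that the closed unit ball of $\mathfrak a$ does not contain $L$ points with pairwise distances at least $\theta/8$. Let $P$ and $\eta$ be given by Lemma 4.1, and choose $t>0$ with $\phi(2t)<\eta/2$.

For a rational number $\lambda>0$ and an integer $r_0\ge1$, let $K=K(\lambda,r_0)$ be the set of harmonic maps such that, for all $r\ge r_0$,
$$h_u(r)\le\lambda r^d,\qquad |\{x\in B_r:\operatorname{gap}(du_x)<t\lambda r^{d-1}\}|\le\tfrac\eta2|B_r|. \tag{6.2}$$
Every $\phi$-regular map of order $d$ lies in one of these countably many sets. Locally uniform convergence of harmonic maps implies $C^1_{\rm loc}$ convergence, so both conditions are closed. As in Lemma 2.4, each $K$ is compact and is metrized by $\delta_1$.

For the rest of the section, constants depend only on $n$, $d$, $N$ and $\phi$ unless otherwise indicated.

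**Lemma 6.1.** *There is an $\varepsilon>0$ with the following property. Suppose that $r\ge r_0$ and $1+\rho\le\varepsilon\lambda r^d$. Then every $\mathcal F\subset K$ of $\delta_{8r}$-diameter at most $\rho$ satisfies the hypothesis of Lemma 4.1.*

*Proof.* Let $u_1,\dots,u_L\in\mathcal F$ and put $\Gamma=t\lambda r^{d-1}$. By (6.2) and (2.1), the inequalities
$$\operatorname{gap}(du_1)\ge\Gamma,\qquad \mathcal Q_{u_au_b}\le C\rho^2/r^2\quad\text{for all }a,b$$
hold on $B_{2r}$ outside a set of density at most $\eta$. We show that a point $x$ at which they hold does not belong to (4.1).

Choose a unit vector $e\in T_xM$ such that the vectors $X_a=du_a(e)$ satisfy $\operatorname{gap}(X_1)\ge\Gamma$. By Lemma 2.2(1),
$$|X_a-\Pi X_b|\le C\rho/r\le C\varepsilon\Gamma. \tag{6.3}$$
For small $\varepsilon$ it follows that $\operatorname{gap}(X_a)\ge\Gamma/2$ for all $a$. Define
$$W_{ab}=\exp_{u_a(x)}^{-1}u_b(x),\qquad w_{ab}=\iota_{X_a}^*W_{ab}\in\mathfrak a.$$
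The symmetries of the curvature tensor give $\langle R_WX,X\rangle=\langle R_XW,W\rangle$. So Lemma 2.2(3) implies
$$\tfrac14\Gamma^2\,|W_{ab}-\iota_{X_a}w_{ab}|^2\le C(1+\rho)\rho^2/r^2,\qquad\text{whence}\qquad |W_{ab}-\iota_{X_a}w_{ab}|\le C\varepsilon\rho.$$
Since $\Pi W_{ba}=-W_{ab}$, the estimates (6.1) and (6.3) also give $|w_{ab}+w_{ba}|\le C\varepsilon\rho$.

The inverse of the exponential map of $N$ does not increase distances, so $|W_{bc}|\ge|W_{ab}-W_{ac}|$ for all $a,b,c$. Apply this at the three vertices of the triangle with indices $1,a,b$. With $y_1=w_{1a}$, $y_2=w_{ab}$ and $y_3=w_{b1}$, we obtain
$$|y_i+y_j|\le|y_k|+C\varepsilon\rho\qquad\text{whenever }\{i,j,k\}=\{1,2,3\}.$$
Square these inequalities and add them, using the identity
$$\sum_{i<j}|y_i+y_j|^2=\sum_k|y_k|^2+|y_1+y_2+y_3|^2.$$
The result is $|y_1+y_2+y_3|^2\le C\varepsilon\rho^2$. Therefore
$$\operatorname{dist}(u_a(x),u_b(x))\le|w_{1a}-w_{1b}|+C\sqrt\varepsilon\,\rho.$$
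Fix $\varepsilon$ with $C\sqrt\varepsilon\le\theta/8$. If $x$ belonged to (4.1), the $L$ points $w_{1a}/\rho$ of the closed unit ball would have pairwise distances at least $\theta/8$. This contradicts the choice of $L$. ∎

We need a quantitative comparison of Hausdorff and covering dimension. It is due to Liokumovich, Lishak, Nabutovsky and Rotman [LLNR]; see also [Pa]. For each integer $q\ge1$ there is an $\epsilon_q>0$ with the following property. If a compact metric space is covered by balls whose radii satisfy $\sum s_i^q\le\epsilon_qw^q$, then it has a continuous map to a finite simplicial complex of dimension at most $q-1$ whose fibers have diameter at most $w$. In particular, it has a finite open cover of multiplicity at most $q$ by sets of diameter less than $2w$.

*Proof of Theorem 1.4.* By the countable sum theorem, it suffices to bound $\dim K$ independently of $\lambda$ and $r_0$.

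Let $R=8^J$ be large, and let $Z$ be a maximal $\tau R$-separated subset of $B_R$, where $\tau\in(0,1)$ is chosen below. The evaluation map $\mathrm{ev}:K\to N^Z$ takes values in a manifold of dimension at most $D=Cm\tau^{-n}$. By Lemma 2.1(4), each fiber has $\delta_R$-diameter at most $C\tau\lambda R^d$. Fix $\tau$ so that this is at most $\rho_J$, where
$$\rho_j=\tfrac\varepsilon2\,\lambda\,8^{(j-1)d}\,8^{j-J}.$$
Note that $\rho_{j-1}=\theta\rho_j$.

Choose $j_0\ge0$ with $8^{j_0}\ge r_0$ and $\frac\varepsilon2\lambda8^{j_0d}\ge1$. For $j_0<j\le J$, Lemma 6.1 applies with $r=8^{j-1}$ and $\rho=\rho_j$. Using Lemma 4.1 repeatedly, we cover each fiber of $\mathrm{ev}$ by $P^J$ sets of $\delta_1$-diameter at most $\rho_{j_0}=C_K8^{-J}$. Here $C_K$ does not depend on $J$.

Fix an integer $q$ with $8^q>P$, and let $w>0$. For large $J$, the theorem quoted above gives each fiber a finite open cover of multiplicity at most $q$ by sets of diameter less than $2w$. Shrink this to a closed cover, and then thicken it slightly. We obtain a family of open subsets of $K$ with the same two properties that covers the fiber. Since $K$ is compact, this family covers the preimage of a neighborhood of the corresponding point of $N^Z$.

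These neighborhoods cover $\mathrm{ev}(K)$. Take a finite open refinement of multiplicity at most $D+1$, and intersect the preimage of each of its members with an associated family. The result is an open cover of $K$ of multiplicity at most $(D+1)q$ by sets of diameter less than $2w$. Since $w$ is arbitrary, $\dim K<(D+1)q$. ∎

## Appendix A. Estimates for the Second Variation

This appendix proves Lemma 2.2. Let $c:[0,1]\to N$ be the geodesic from $y$ to $y'$, and let $V$ be the Jacobi field along $c$ with end values $X$ and $X'$. The second variation formula reads
$$Q(X,X')=\int_0^1\Big(|V'|^2+\langle R_{\dot c}V,V\rangle\Big)\,dt. \tag{A.1}$$
Since $R_{\dot c}\ge0$, item (1) follows from the Cauchy–Schwarz inequality.

For $\mu>0$ and any path $z$ in a Euclidean space, comparison with the solution of $z''=\mu^2z$ that has the same end values gives
$$\int_0^1\big(|z'|^2+\mu^2|z|^2\big)\,dt\ \ge\ \mu\,\frac{(|z(0)|^2+|z(1)|^2)\cosh\mu-2\langle z(0),z(1)\rangle}{\sinh\mu}\ \ge\ \mu\tanh(\mu/2)\,|z(0)|^2.$$
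The right side is at least $\frac{\mu^2}{2+\mu}|z(0)|^2$, because $\tanh s\ge s/(1+s)$.

If the curvature is at most $-1$, apply this with $\mu=|W|$ to the normal part of $V$, written in a parallel frame. This proves item (2). If $N$ is symmetric, then $R_{\dot c}$ is parallel along $c$, and its eigenvalues $\mu^2$ satisfy $\mu\le C_N|W|$. Applying the inequality in each eigenspace proves item (3).

For item (4), the map $(u,v):M\to N\times N$ is harmonic and the distance function is convex on $N\times N$. Hence $f=\operatorname{dist}(u,v)$ is subharmonic, and $\Delta(f^2/2)=\mathcal Q_{uv}$. Item (1) and the first variation formula give $|\nabla f|^2\le\mathcal Q_{uv}$ almost everywhere. For a compactly supported Lipschitz function $\chi$ we therefore have
$$\int\chi^2\mathcal Q_{uv}=-2\int\chi f\,\langle\nabla\chi,\nabla f\rangle\le\tfrac12\int\chi^2\mathcal Q_{uv}+2\int f^2|\nabla\chi|^2.$$
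Take $\chi=1$ on $B_{2r}$, supported in $B_{4r}$, with $|\nabla\chi|\le1/r$. Lemma 2.1(1) then gives (2.1). ∎
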